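\documentclass{article}
\usepackage{amsmath,amssymb,latexsym,hyperref}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{remarks}{\begin{trivlist}\item[]{\bf Remarks.}}{\end{trivlist}}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof.}}{\hfill$\Box$\end{trivlist}}
\newcommand{\me}{{\mathbb E}}
\newcommand{\pr}{{\mathbb P}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bU}{{\bf U}}
\newcommand{\bA}{{\bf A}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section*{THE MITTAG--LEFFLER PROCESS AND THE NUMBER OF STATES OF A MEAN-FIELD SPIN GLASS}

\begin{abstract}
Draw $n$ configurations from the Gibbs measure of a mixed $p$-spin model with $N$ spins, and link two of them if their overlap exceeds $q$. We show that the number of clusters, divided by $n^{x_N(q)}$, where $x_N$ is the distribution function of the overlap, converges to the Mittag--Leffler process. The convergence holds jointly at finitely many levels $q$ above the bottom of the limiting overlap distribution and outside a set of vanishing length. The sample size may grow faster than every power of $N$. The temperature is arbitrary, and the coefficients of the model are assumed to decay at most exponentially. The main ingredient is a quantitative form of Parisi ultrametricity: at these levels the ultrametric inequality holds up to an error $\exp(-(\log N)^{1/8})$, except with probability $\exp(-N^{1-o(1)})$.

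\vspace{2mm}
\noindent Keywords: block counting process; Bolthausen--Sznitman coalescent; Ghirlanda--Guerra identities; Mittag--Leffler process; spin glass; ultrametricity

\vspace{2mm}
\noindent 2020 Mathematics Subject Classification: Primary 60K35; 60F05 Secondary 60J90; 82B44
\end{abstract}

\subsection{Introduction and main results}\label{intro}

The Bolthausen--Sznitman coalescent $(\Pi_t)_{t\ge0}$ is the $\Lambda$-coalescent driven by Lebesgue measure on $[0,1]$, see \cite{bs,pitman}. Write ${\cal N}_t^{(n)}$ for the number of blocks of $\Pi_t$ that meet $\{1,\ldots,n\}$. M\"ohle \cite{moehle} proved that
\begin{equation}\label{moehle}
 \big({\cal N}_t^{(n)}/n^{e^{-t}}\big)_{t\ge0}\ \to\ (X_t)_{t\ge0},\qquad n\to\infty,
\end{equation}
in the sense of finite-dimensional distributions and in the Skorohod space. The limit is the Mittag--Leffler process. This Markov process starts at $1$ and moves in time $t$ from $z$ to $z^{e^{-t}}$ times an independent random variable with moments $m!/\Gamma(1+me^{-t})$. For related results and for other coalescents see \cite{baurbertoin,kukla,vetter}.

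The coalescent $\Pi$ was invented in order to describe spin glasses. It is the genealogy of Ruelle's cascades \cite{ruelle}, which govern the clustering of samples from a Gibbs measure once the number $N$ of spins has been sent to infinity. Thus (\ref{moehle}) counts the states of a spin glass, but only in the iterated limit $N\to\infty$, then $n\to\infty$. It does not tell whether a system of given size has the many light states on which the count depends. We prove that it does, for samples much larger than any power of $N$.

Let $\Sigma$ be a finite set of unit vectors on which some group of orthogonal maps acts transitively. Let $H$ be a centered Gaussian field on $\Sigma$ with
\begin{equation}\label{cov}
 \me(H(\sigma)H(\tau))\ =\ \sum_{p\ge1}b_p(\sigma\cdot\tau)^p,\qquad
 b_1\ge0,\quad b_p\ge V\rho^p\ \mbox{ for }p\ge2,
\end{equation}
and $\sum_pb_p<\infty$. Everything depends on an index $N$, except for the constant $\rho\in(0,1/2]$, and $V\to\infty$ as $N\to\infty$. The main example is the mixed $p$-spin model, where $\Sigma=\{\pm N^{-1/2}\}^N$ and $b_p=N\beta_p^2$. The temperature is absorbed into the $\beta_p$. The following cases are covered.
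\begin{enumerate}
\item[(i)] Fixed coefficients with $\beta_p^2\ge\rho^p$ for $p\ge2$. Here $V=N$.
\item[(ii)] Even models with $\beta_{2p}^2\ge\rho^p$ for $p\ge2$. Again $V=N$, and $\sigma$ is replaced by $\sigma\otimes\sigma$, so that overlaps are squared.
\item[(iii)] Any mixed $p$-spin model, for example the Sherrington--Kirkpatrick (SK) model, plus an independent perturbation with covariance $V\sum_{p\ge2}\rho^p(\sigma\cdot\tau)^p$, where $V$ is an arbitrarily small power of $N$.
\end{enumerate}
The Gibbs measure is the probability measure $G$ on $\Sigma$ proportional to $e^H$. Given $H$, the replicas $\sigma^1,\sigma^2,\ldots$ are independent with law $G$. The symbols $\pr$ and $\me$ refer to the joint law of $H$ and the replicas. Put $R_{ij}:=\sigma^i\cdot\sigma^j$, let $\zeta$ be the law of $R_{12}$, and let $x_N(q):=\pr(R_{12}\le q)$. We fix $0<q_0<q_*<1$ and $x_0>0$ and assume throughout that
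\begin{equation}\label{x0}
 x_N(q_0)\ \ge\ x_0\qquad\mbox{for all large }N.
\end{equation}
In cases (i) and (ii), under the usual condition $\sum_p2^p\beta_p^2<\infty$, the law $\zeta$ converges to the Parisi measure (in case (ii), to its image under squaring), see \cite[Section 3.7]{panchenkobook}. Then (\ref{x0}) holds, for some $x_0$, whenever $q_0$ exceeds the smallest point of the support of this measure. If $\beta_1=0$, that point is $0$ \cite{auffingerchen}.

Let $K_n(q)$ be the number of connected components of the graph on $\{1,\ldots,n\}$ in which $i$ and $j$ are adjacent if $R_{ij}>q$. As $q$ decreases the components merge, so $K_n$ is the block counting process of the sample. Define
$$
 L\ :=\ (\log V)^{1/8}.
$$
A level $q\in[q_*,1-e^{-L/2})$ is called {\em regular} if $\zeta([q-e^{-L/2},q+e^{-L/2}])\le e^{-L/4}$. By Fubini's theorem, the levels in $[q_*,1]$ which are not regular have Lebesgue measure at most $3e^{-L/4}$.

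\begin{theorem}\label{main}
Let $n=n_N\to\infty$ with $\log\log n\le L/5$. Let $q_1\ge\cdots\ge q_k$ be regular levels, depending on $N$, such that $x_N(q_i)\to e^{-t_i}$. Then, as $N\to\infty$,
\begin{equation}\label{conv}
 \bigg(\frac{K_n(q_1)}{n^{x_N(q_1)}},\ldots,\frac{K_n(q_k)}{n^{x_N(q_k)}}\bigg)\ \to\ (X_{t_1},\ldots,X_{t_k})\qquad\mbox{in distribution.}
\end{equation}
\end{theorem}

In cases (i)--(iii) one may take $n=\lceil\exp((\log N)^a)\rceil$ with any $a>0$. Nothing is assumed about the type of replica symmetry breaking. The proof rests on the following bound for the ultrametric defect.

\begin{theorem}\label{ultra}
There is a constant $C=C(\rho,q_0,x_0)$ such that, for all large $N$,
$$
 \pr\big(R_{13}\wedge R_{23}\ge q_*,\ R_{12}<R_{13}\wedge R_{23}-e^{-L}\big)\ \le\ \exp(-Ve^{-CL^7})\ =\ \exp(-V^{1-o(1)}).
$$
\end{theorem}

At levels which the overlap avoids, the sample may be stretched exponentially large. Such gaps are expected when there are finitely many steps of replica symmetry breaking. Exponentially rare overlaps are studied in \cite{baj}.

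\begin{theorem}\label{gap}
Let $1>q_1\ge\cdots\ge q_k>q_*$ be fixed, with $x_N(q_i)\to e^{-t_i}$. Suppose that, for some $\gamma>0$ and all large $N$, a fixed neighborhood of each $q_i$ has $\zeta$-measure at most $\exp(-V^\gamma)$. Then there is $\gamma'>0$ such that (\ref{conv}) holds whenever $n\to\infty$ and $n\le\exp(V^{\gamma'})$.
\end{theorem}

\begin{remarks}
1. For a fixed number of replicas and a fixed error, ultrametricity is Panchenko's theorem \cite{panchenko}. Together with the Ghirlanda--Guerra identities \cite{gg} it identifies the limit as a Ruelle cascade. Aronow and Lopatto \cite{al} recently extended this description to mixed even models which need not be generic, including the SK model. These results provide no rate. Jagannath \cite{jagannath} constructed approximate clusters at finite $N$. His quantitative version assumes a rate of convergence $D(N)$, whose determination he names as the main difficulty, and then yields a power of $\log\log\log(1/D(N))$ clusters. For the SK model, quantitative estimates for certain triples of replicas are obtained in \cite{openai} by free energy comparisons. We know of no earlier limit law for the number of clusters of a mixed $p$-spin model at a prescribed growing sample size.

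2. The proof also yields a rate for fixed $n$. The partitions of the sample at $k$ regular levels are within total variation distance $O(e^{-L/4})$ of the Bolthausen--Sznitman $n$-coalescent at the times $-\log x_N(q_i)$.

3. The usual proofs of the Ghirlanda--Guerra identities test the overlap with polynomials. A polynomial of degree $d$ costs a factor $e^{Cd}$, so this resolves the overlap only to order $1/\log N$. Since a change of the exponent $x_N(q)$ by $1/\log n$ already affects (\ref{conv}), this does not suffice even for $n=N$. We therefore use polynomials which depend on the disorder. Ultrametricity at one scale produces such polynomials, a transport inequality turns them into overlap identities at a finer scale, and these identities give ultrametricity at half the original scale.
\end{remarks}

Section \ref{gibbs} contains the transport inequality, and Section \ref{scales} the induction over scales which proves Theorem \ref{ultra}. In Section \ref{moment} we compute two moments of a smoothed cluster count. Theorems \ref{main} and \ref{gap} are deduced in Section \ref{proof}. A standard approximation lemma is deferred to the appendix.

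We do not reach the power law rate suggested in \cite{jagannath}. Whether $e^{-L}$ can be replaced by a negative power of $V$ in Theorem \ref{ultra} remains open. Our assumptions also exclude the unperturbed SK model and deterministic external fields.

\subsection{The Gibbs measure seen from the replicas}\label{gibbs}

For $F:\Sigma\to\rz$ let $\av F:=\sum_\tau F(\tau)G(\tau)$. For $s\in\Sigma^n$ let $\pr_s$ and $\me_s$ denote conditioning on $(\sigma^1,\ldots,\sigma^n)=s$, and let $R_i$ be the function $\tau\mapsto\sigma^i\cdot\tau$. Define
$$
 \alpha_s(F)\ :=\ n\,\me_s\av F,\qquad \Psi_s(F)\ :=\ -\log\me_s\big(\av{e^F}^{-n}\big).
$$
Thus $\alpha_s/n$ is the conditional law of $\sigma^{n+1}$. By transitivity, for a single replica,
\begin{equation}\label{trans}
 \alpha_\sigma(f(R_1))\ =\ \zeta(f)\ :=\ \int f\,{\rm d}\zeta,\qquad\sigma\in\Sigma.
\end{equation}
If $G$ had a Dirichlet distribution under $\pr_s$ with parameter $\alpha_s$, then $\Psi_s$ would equal $\alpha_s$. We show that this equality nearly holds for a large class of functions.

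\subsubsection{Convexity}

Given a replica, the disorder has a log-concave law. This fact and the symmetry behind (\ref{trans}) have been used for the SK model in \cite{alquant,openai}.

\begin{lemma}\label{convex}
We have $\Psi_s(F)\ge\alpha_s(F)$. Moreover, let $s=(\sigma^1,\ldots,\sigma^n)$, let $s'=(\sigma^l)_{l\in I}$ with $I\neq\emptyset$, and let the function $F$ be determined by $s'$. Then
\begin{equation}\label{tower}
 \me\Big(\exp\Big(\sum_{l\notin I}F(\sigma^l)-\Psi_s(F)\Big)\,\Big|\,s'\Big)\ =\ e^{-\Psi_{s'}(F)}.
\end{equation}
\end{lemma}
\begin{proof}
Write $H$ as a linear image of a standard Gaussian vector $z$. Up to a factor not depending on $F$, $e^{-\Psi_s(F)}$ equals
$$
 \int\exp\Big(-\frac{|z|^2}2+\sum_{l=1}^nH(\sigma^l)-n\log\sum_\tau e^{H(\tau)+F(\tau)}\Big)\,{\rm d}z.
$$
The integrand is log-concave in $(z,F)$, so $\Psi_s$ is convex by Pr\'ekopa's theorem \cite{prekopa}. It vanishes at $0$ and its derivative there is $\alpha_s$. This proves the inequality. The left side of (\ref{tower}) is the conditional expectation of $\av{e^F}^{-n}\prod_{l\notin I}e^{F(\sigma^l)}$ given $s'$. Averaging first over the replicas outside $I$ leaves $\av{e^F}^{-|I|}$.
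\end{proof}

\subsubsection{A transport inequality}

For a polynomial $v(\tau)=\sum_pv_p\cdot\tau^{\otimes p}$ with symmetric tensors $v_p$ put $\|v\|:=\sum_p\rho^{-p/2}|v_p|$, where $|\cdot|$ is the Euclidean norm. Then $\|vv'\|\le\|v\|\,\|v'\|$, and $|v|\le\|v\|$ on $\Sigma$. For a given realization of $G$, call $F$ {\em $(\eps,B,T)$-tame} if there is a polynomial $v$ without constant and linear terms such that
$$
 \|v\|\le B\qquad\mbox{and}\qquad G(|F-v|>\eps)\le e^{-T}.
$$
The polynomial may depend on $G$ in an arbitrary way.

\begin{lemma}\label{transport}
Let $0<\eps\le1/2$, $B\ge1$ and $B^3/\eps^2\le T\le V$. Let $s\in\Sigma^n$, and let $F:\Sigma\to[-1,1]$ be a deterministic function which is $(\eps,B,T)$-tame with $\pr_s$-probability at least $1-\eps$. Then
$$
 0\ \le\ \Psi_s(tF)-t\alpha_s(F)\ \le\ 18n\eps|t|,\qquad|t|\le\eps^2T/B^3.
$$
\end{lemma}

We shift the disorder in two opposite directions by an amount depending on the disorder. Shifts of this kind are known from arguments of Mermin--Wagner type \cite{richthammer,milospeled}.

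\begin{proof}
Let $\varphi(\tau):=(\rho^{p/2}\tau^{\otimes p})_{p\ge2}$, so that $|\varphi(\tau)|\le1$, and let ${\cal H}$ be the finite-dimensional span of $\varphi(\Sigma)$. We identify $w\in{\cal H}$ with the function $w(\tau):=w\cdot\varphi(\tau)$. A polynomial $v$ as in the definition of tameness agrees on $\Sigma$ with some $w\in{\cal H}$ with $|w|\le\|v\|$. By (\ref{cov}) we may write $H=H_0+g$, where $g$ is a centered Gaussian vector in ${\cal H}$ with covariance $V\,{\rm Id}$ and $H_0$ is independent of $g$.

Put $\lambda:=T/(2B)$ and $\kappa:=\eps\lambda/B^2$, and note that $\eps\lambda\ge1$. Let $w=w(H_0,g)$ be the minimizer of the strongly convex function
$$
 \Theta(u)\ :=\ \frac\kappa2|u|^2+\log\av{e^{\lambda(F-u)}}+\log\av{e^{-\lambda(F-u)}},\qquad u\in{\cal H}.
$$
The sum of the two logarithms is nonnegative. Always $\Theta(w)\le\Theta(0)\le2\lambda$, so $w$ is bounded. If $F$ is tame, with polynomial $v$, then $\lambda|F-v|\le2\lambda B=T$ everywhere. Hence $\av{e^{\pm\lambda(F-v)}}\le e^{\eps\lambda}+1$ and $\Theta(w)\le4\eps\lambda$. It follows that
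\begin{equation}\label{theta}
 \me_s\Theta(w)\le6\eps\lambda,\qquad\me_s|w|^2\le12B^2.
\end{equation}

Let $m_\pm$ and $C_\pm$ be the mean and the covariance operator of $\varphi$ under the probability measures proportional to $e^{\pm\lambda(F-w)}G$. The minimizer solves $\kappa w=\lambda(m_+-m_-)$. By the implicit function theorem it is smooth in $g$, with derivative
$$
 A\ =\ \lambda M^{-1}(C_+-C_-),\qquad M:=\kappa\,{\rm Id}+\lambda^2(C_++C_-).
$$
This operator is similar to the symmetric operator $\lambda M^{-1/2}(C_+-C_-)M^{-1/2}$, which has operator norm at most $1/\lambda$ and trace norm at most $(\lambda/\kappa){\rm tr}(C_++C_-)\le2\lambda/\kappa$. So $A$ has real eigenvalues in $[-1/\lambda,1/\lambda]$, and ${\rm tr}(A^2)\le2/\kappa$.

Now let $|t|\le\eps^2T/B^3$, which is at most $\lambda/2$. For fixed $H_0$ the map $g\mapsto g-tw$ is proper and has positive Jacobian determinant. By Hadamard's theorem it is a diffeomorphism of ${\cal H}$. Under $\pr_s$ and given $H_0$, the density of $g$ is proportional to
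$$
 \exp\Big(-\frac{|g|^2}{2V}+\sum_lg(\sigma^l)\Big)\Big(\sum_\tau e^{H_0(\tau)+g(\tau)}\Big)^{-n}.
$$
Substituting $g-tw$ for $g$ therefore gives
$$
 e^{-\Psi_s(tF)}=\me_s\bigg(\exp\Big(\frac{t\,g\cdot w}V-t\sum_lw(\sigma^l)-\frac{t^2|w|^2}{2V}\Big)\frac{\det({\rm Id}-tA)}{\av{e^{t(F-w)}}^n}\bigg).
$$
Apply Jensen's inequality for $t$ and for $-t$ and add the results. The terms linear in $t$ cancel, and $\Psi_s(tF)+\Psi_s(-tF)$ is at most
$$
 \me_s\Big(\frac{t^2|w|^2}V+n\log\big(\av{e^{t(F-w)}}\av{e^{-t(F-w)}}\big)-\log\det({\rm Id}-t^2A^2)\Big).
$$
By (\ref{theta}) the first term contributes at most $12t^2B^2/V\le6\eps|t|$. By H\"older's inequality the second is at most $n(|t|/\lambda)\Theta(w)$, and contributes at most $6n\eps|t|$. The third is at most $\frac43t^2{\rm tr}(A^2)\le3t^2/\kappa\le6\eps|t|$. Since $\Psi_s(\pm tF)\ge\pm t\alpha_s(F)$, the lemma follows.
\end{proof}

Call a deterministic function $f:[-1,1]\to[0,1]$ {\em $(\eps,B,T)$-good} if $f(R_1)$ is $(\eps,B,T)$-tame with probability at least $1-e^{-T}$. Good functions satisfy Ghirlanda--Guerra identities even conditionally on very unlikely samples.

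\begin{corollary}\label{ident}
Let $0<\eps\le1/6$, $B\ge1$, $T\le V$ and $t_*:=\eps^2T/B^6\ge1/\eps$. Let $f,f'$ be $(\eps,B,T)$-good, let $s=(\sigma^1,\ldots,\sigma^n)$, and let
$$
 F=f(R_i)f'(R_j)\qquad\mbox{or}\qquad F=af(R_i)+a'f'(R_j),\quad|a|+|a'|\le1.
$$
Suppose that $F$ is determined by $s'=(\sigma^l)_{l\in I}$, $I\ne\emptyset$. Then, for all $s$ outside a set of probability at most $3e^{-\eps t_*}$,
\begin{align}
 0\le\Psi_s(tF)-t\alpha_s(F)&\le55n\eps|t|,\qquad|t|\le t_*,\label{lin}\\
 \Big|\alpha_s(F)-\alpha_{s'}(F)-\sum_{l\notin I}F(\sigma^l)\Big|&\le55n\eps.\label{gg}
\end{align}
\end{corollary}
\begin{proof}
With probability at least $1-2e^{-T}$ the function $F$ is $(3\eps,B^2,T-1)$-tame. By Markov's inequality, Lemma \ref{transport} applies with these parameters to all $s$ outside a set of probability $e^{-T}/\eps\le e^{-\eps t_*}$. This gives (\ref{lin}) with the constant $54$. For $t=\pm t_*$, Lemma \ref{convex} and Markov's inequality show that
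$$
 t\Big(\alpha_{s'}(F)+\sum_{l\notin I}F(\sigma^l)\Big)\ \le\ \Psi_s(tF)+\eps t_*
$$
except with probability $e^{-\eps t_*}$ for each sign. Combining the two bounds gives (\ref{gg}).
\end{proof}

\subsection{Ultrametricity on small scales}\label{scales}

In this section $N$ is large, $\eps:=e^{-2L}$, and constants $C$ depend only on $\rho$, $q_0$ and $x_0$. A {\em step of width $\eta$ at $c$} is a function $f:[-1,1]\to[0,1]$ with $f(r)=0$ for $r\le c$ and $f(r)=1$ for $r\ge c+\eta$. A triple $(\sigma^1,\sigma^2,\sigma^3)$ is a {\em $(q,\delta)$-violation} if $R_{13}\wedge R_{23}\ge q$ and $R_{12}<R_{13}\wedge R_{23}-\delta$. We alternate between two properties.
\begin{description}
\item[$\bU(q,\delta,T)$:] Three replicas form a $(q,\delta)$-violation with probability at most $e^{-T}$.
\item[$\bA(q,\eta,B,T)$:] At every $c\ge q$ there is an $(\eps,B,T)$-good step $f_c$ of width $\eta$.
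\end{description}

\subsubsection{From good steps to ultrametricity}

Case 2 of the next proof is a quantitative version of the duplication argument of Panchenko \cite{panchenko}. On its own it gives an error of order $\sqrt\eta$, which is too weak for an induction. Case 1 removes this loss.

\begin{lemma}\label{AtoU}
Let $q\ge q_0$, $\delta>0$, $e^{-L}/100\le\eta\le1/2$, $B\ge1$, $T\le V$ and $T':=e^{-9L}T/B^6\ge\sqrt V$. Then $\bU(q,\delta,T)$ and $\bA(q,\eta,B,T)$ together imply $\bU(q+2\eta,\delta',T')$, where
$$
 \delta'\ :=\ 5\eta+2\sqrt{3\eta(\delta+6\eta)}.
$$
\end{lemma}
\begin{proof}
Suppose the conclusion fails. By symmetry and the pigeonhole principle there are multiples $a,b,c$ of $\eta$ with
\begin{equation}\label{abc}
 q+\eta<b\le c,\qquad b-a>\delta'-\eta,
\end{equation}
such that the event
$$
 \Omega_0:=\{R_{12}\in[a,a+\eta),\ R_{13}\in[b,b+\eta),\ R_{23}\in[c,c+\eta)\}
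$$
has probability at least $e^{-2T'}$. Corollary \ref{ident} applies to the steps $f_r$, $r\ge q$, with $\eps t_*=e^{3L}T'$. By (\ref{x0}), $\zeta(f_r)\le1-x_0$.

\vspace{1mm}
{\bf Case 1.} Assume that $c-b\ge\delta+3\eta$. Let $s=(\sigma^1,\sigma^2,\sigma^3)\in\Omega_0$ and define
$$
 F_1:=f_{c-\eta}(R_2)f_{b-\eta}(R_1),\quad F_2:=f_{c-\eta}(R_3)(1-f_{b-\eta}(R_1)),\quad F_3:=f_{b+\eta}(R_3).
$$
The function $F_1\ge0$ is determined by $(\sigma^1,\sigma^2)$, and $F_1(\sigma^3)=1$. The function $F_2\ge0$ is determined by $(\sigma^1,\sigma^3)$, and $F_2(\sigma^2)=1$. Finally, $F_3$ is determined by $\sigma^3$, with $F_3(\sigma^1)=0$ and $F_3(\sigma^2)=1$. By (\ref{gg}), (\ref{trans}) and the linearity of $\alpha_s$,
\begin{equation}\label{mass}
 \alpha_s(F_1)\ge1-C\eps,\qquad\alpha_s(F_2)\ge1-C\eps,\qquad\alpha_s(F_3)\le2-x_0+C\eps
\end{equation}
for all $s\in\Omega_0$ outside a set of probability $12e^{-\eps t_*}$.

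Let $D$ be the set of all $\tau$ such that $(\tau,\sigma^3,\sigma^2)$ is a $(q,\delta)$-violation. Always $F_1+F_2\le1$. If $\tau\notin D$ and $F_1(\tau)+F_2(\tau)>0$, then $R_3(\tau)\ge c-\eta-\delta\ge b+2\eta$, so $F_3(\tau)=1$. Hence $F_1+F_2\le F_3+1_D$. By $\bU(q,\delta,T)$, we have $\alpha_s(1_D)\le\eps$ outside a set of probability $3e^{-T}/\eps$. The exceptional sets are too small to cover $\Omega_0$. Therefore (\ref{mass}) gives $x_0\le C\eps$, a contradiction.

\vspace{1mm}
{\bf Case 2.} Assume that $c-b<\delta+3\eta$, and put $k:=\lceil1/\eta\rceil$. Let $n\le3k$, and let $\Omega\subseteq\Sigma^n$ be a set on which $R_{ln}<c+\eta$ for all $l<n$. Let $\Omega'$ be the set of all $(\sigma^1,\ldots,\sigma^{n-1},\tau^1,\ldots,\tau^k)$ such that each $(\sigma^1,\ldots,\sigma^{n-1},\tau^i)$ lies in $\Omega$ and $\tau^i\cdot\tau^j<c+2\eta$ for $i\ne j$. We claim that, if $y\ge\sqrt V$ and $t:=4y/x_0\le\eps t_*$, then
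\begin{equation}\label{dup}
 \pr(\Omega)\ge e^{-y}\qquad\mbox{implies}\qquad\pr(\Omega')\ge e^{-(k+1)t}.
\end{equation}

Take $F:=f_{c+\eta}(R_n)$. On $\Omega$ it vanishes at $\sigma^1,\ldots,\sigma^{n-1}$. Since $n\eps\to0$, Corollary \ref{ident} shows that $\Psi_s(tF)\le t(1-x_0/2)=t-2y$ on a subset of $\Omega$ of probability at least $e^{-y}/2$. Define
$$
 d(\sigma):=\max\big(e^{-t},G(\{\tau:\sigma\cdot\tau\ge c+2\eta\})\big),\qquad G'(\sigma):=G(\sigma)/d(\sigma),
$$
and let $S:=\{\tau:(\sigma^1,\ldots,\sigma^{n-1},\tau)\in\Omega\}$. We have $\av{e^{tF}}^n\ge\av{e^{tF}}\ge e^td(\sigma^n)$. Hence
$$
 \me G'(S)\ =\ \me\big(1_\Omega/d(\sigma^n)\big)\ \ge\ e^t\,\me\big(1_\Omega\av{e^{tF}}^{-n}\big)\ \ge\ e^y/2\ \ge\ k^2+1.
$$
As $G'(S)\le e^t$, the event $\{G'(S)\ge k^2\}$ has probability at least $e^{-t}$. Call $\sigma,\tau$ close if $\sigma\cdot\tau\ge c+2\eta$. By the inequality of the arithmetic and geometric means and by symmetry,
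$$
 \sum_{\sigma,\tau\in S\ {\rm close}}G'(\sigma)G'(\tau)\ \le\ \sum_{\sigma,\tau\in S\ {\rm close}}\frac{G(\sigma)G(\tau)}{d(\sigma)^2}\ \le\ G'(S).
$$
So on that event the tuples in $S^k$ without a close pair have $(G')^{\otimes k}$-measure at least $G'(S)^k/2\ge1$. Their $G^{\otimes k}$-measure is at least $e^{-kt}$, which proves (\ref{dup}).

Starting with $\Omega_0$ and $y=2T'$, apply (\ref{dup}) to each of the three original replicas in turn. The values of $t$ which occur are at most $Ck^2T'\le\eps t_*$. The final event has positive probability. Hence there exist three families of $k$ points each, whose barycenters satisfy
$$
 m_1\cdot m_2<a+\eta,\quad m_1\cdot m_3\ge b,\quad m_2\cdot m_3\ge c,\quad|m_i|^2\le c+3\eta.
$$
Add mutually orthogonal components in three new dimensions, so that $|m_i|^2=c+3\eta$. The triangle inequality gives $\sqrt{c-a+2\eta}\le\sqrt{c-b+3\eta}+\sqrt{3\eta}$. Squaring yields
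$$
 b-a\ \le\ 4\eta+2\sqrt{3\eta(c-b+3\eta)}\ \le\ \delta'-\eta,
$$
which contradicts (\ref{abc}).
\end{proof}

\subsubsection{From ultrametricity to good steps}

In the next two lemmas we assume $\bU(q,\delta,T)$ with
$$
 q\ge q_0,\qquad e^{-L}\le\delta\le L^{-2}/2,\qquad\sqrt V\le T\le V,
$$
and we put $\Delta:=10^4L\delta$. The first lemma shows that a ramp of width $\Delta$ in the overlap is close to a linear function, except on a set of very small Gibbs measure. Its proof uses Maurey's sampling argument \cite{pisier} and Gromov's tree approximation \cite{gromov}.

\begin{lemma}\label{linear}
Let $c\ge q$ and $h(r):=\min(1,\max(0,\frac12+(r-c)/\Delta))$. With probability at least $1-6e^{-T/2}$ there is a vector $w$, depending on $G$ and $\sigma^1$, such that $|w|\le\Delta^{-1/2}$ and
$$
 G\big(\{\tau:R_1(\tau)\ge q+\delta,\ |h(R_1(\tau))-w\cdot\tau|>1/25\}\big)\ \le\ e^{-T/30}.
$$
\end{lemma}
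\begin{proof}
Call a triple bad if in some order it is a $(q,\delta)$-violation. By Markov's inequality, with probability at least $1-6e^{-T/2}$, the bad triples have $G^{\otimes3}$-measure at most $e^{-T/2}$, and the pairs forming a bad triple with $\sigma^1$ have $G^{\otimes2}$-measure at most $e^{-T/2}$. Fix such $G$ and $\sigma^1$.

Put $y:=T/20$ and $S:=\{R_1\ge q+\delta\}$, and abbreviate $h(R_1(\tau))$ to $h(\tau)$. Let $w$ minimize
$$
 |w|^2+e^y\av{e_w^2},\qquad e_w(\tau):=1_S(\tau)\big(|h(\tau)-w\cdot\tau|-1/50\big)_+,
$$
and let $J\le e^y$ be the minimum. It suffices to prove that $J\le1/\Delta$, since the set in the lemma then has measure at most $2500e^{-y}/\Delta$. Consider the signed measure
$$
 \nu(\tau)\ :=\ e^ye_w(\tau)\,{\rm sgn}(h(\tau)-w\cdot\tau)\,G(\tau),
$$
and let $|\nu|$ be its total variation. Minimality gives $w=\sum_\tau\nu(\tau)\tau$, and consequently
\begin{equation}\label{dual}
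 \nu(h)\ =\ |w|^2+\sum_\tau\nu(\tau)(h(\tau)-w\cdot\tau)\ =\ J+|\nu|/50.
\end{equation}
If $|\nu|\le1$, then $J\le1$ and we are done. Otherwise the probability measure $|\nu(\cdot)|/|\nu|$ has density at most $e^y(1+|w|)\le e^{2y}$ with respect to $G$.

Draw $m:=\lceil1/\delta\rceil$ independent points $\tau_1,\ldots,\tau_m$ from this measure, and put $\tau_0:=\sigma^1$ and $a_i:={\rm sgn}(\nu(\tau_i))/m$. A bad triple occurs among $\tau_0,\ldots,\tau_m$ with probability at most $(m+1)^3e^{6y-T/2}<1/2$. By Chebyshev's inequality each of the bounds
\begin{equation}\label{sample}
 \Big|\sum_{i=1}^ma_ih(\tau_i)-\frac{\nu(h)}{|\nu|}\Big|\le2\sqrt\delta,\qquad\Big|\sum_{i=1}^ma_i\tau_i-\frac w{|\nu|}\Big|\le2\sqrt\delta
\end{equation}
fails with probability at most $1/4$. Fix a sample without bad triples which satisfies (\ref{sample}).

The sample lies in $S$, so all overlaps $\tau_i\cdot\tau_j$ are at least $q$. Hence all triples satisfy the ultrametric inequality up to $\delta$. Let $U_{ij}$ be the maximum, over all paths from $i$ to $j$ in $\{0,\ldots,m\}$, of the smallest overlap along the path, with $U_{ii}:=1$. Repeated halving of a path shows that
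$$
 0\ \le\ U_{ij}-\tau_i\cdot\tau_j\ \le\ \delta\lceil\log_2m\rceil\ \le\ 2L\delta.
$$
For $r\in[0,1)$ the relation $U_{ij}>r$ is an equivalence relation. Writing $U_{ij}=\int_0^11_{\{U_{ij}>r\}}{\rm d}r$, keeping only the class of $0$, and using the Cauchy--Schwarz inequality, we obtain
$$
 \sum_{i,j=1}^ma_ia_jU_{ij}\ \ge\ \int_{c-\Delta/2}^{c+\Delta/2}\Big(\sum_{i=1}^ma_i1_{\{U_{0i}>r\}}\Big)^2{\rm d}r\ \ge\ \Delta\Big(\sum_{i=1}^ma_ih(U_{0i})\Big)^2.
$$
The left side is at most $|\sum_ia_i\tau_i|^2+2L\delta$. Together with (\ref{sample}) this gives
$$
 \frac{\nu(h)}{|\nu|}\ \le\ 2\sqrt\delta+\frac{2L\delta}\Delta+\frac1{\sqrt\Delta}\Big(\frac{|w|}{|\nu|}+2\sqrt\delta+\sqrt{2L\delta}\Big)\ \le\ \frac{|w|}{|\nu|\sqrt\Delta}+\frac1{50}.
$$
By (\ref{dual}), $J\le|w|/\sqrt\Delta\le\sqrt{J/\Delta}$. Hence $J\le1/\Delta$.
\end{proof}

To remove constant and linear terms from a polynomial we multiply it by
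\begin{equation}\label{chi}
 \chi\ :=\ 1-(1-R_1^2)^d,\qquad d:=\lceil q_0^{-2}\log(10/\eps)\rceil.
\end{equation}
This polynomial takes values in $[0,1]$ on $\Sigma$, is at least $1-\eps/10$ where $R_1\ge q_0$, and has norm at most $\eps^{-C}$.

\begin{lemma}\label{UtoA}
Property $\bA(q+L^{-2},\delta/100,e^{CL^6},T/30)$ holds.
\end{lemma}
\begin{proof}
Let $\eta:=\delta/100$ and $q+L^{-2}\le c<1$. (For $c\ge1$ the step is the zero function.) Let $u(\tau):=w\cdot\tau$ with $w$ from Lemma \ref{linear}, so that $\|u\|\le Ce^L$. We use the step polynomials of Lemma \ref{poly}.

Let $P$ be a step polynomial on $[c-\Delta/2,c+\Delta/2]$, rising between $c$ and $c+\eta$, with precision $\eps/10$. Its degree is at most $CL^2$, so $\|P(R_1)\|\le B_1:=e^{CL^3}$. Let $f_c$ be the step at $c$ which agrees with $P$ on $(c,c+\eta)$. This function is deterministic.

Let $Q_1$ and $Q_2$ be step polynomials on $[-1,2]$ with precision $\eps/(10B_1)$, rising between $0.1$ and $0.2$ and between $0.8$ and $0.9$, respectively. Their degrees are at most $CL^3$. Hence
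$$
 \tilde v\ :=\ (Q_1(u)-Q_2(u))P(R_1)+Q_2(u)
$$
satisfies $\|\tilde v\|\le B_2:=e^{CL^4}$. At every point with $|u-h(R_1)|\le1/25$ we have $|\tilde v-f_c(R_1)|\le3\eps/10$, for the following reasons.
\begin{itemize}
\item If $|R_1-c|>\Delta/2$, then $Q_1(u)$ and $Q_2(u)$ lie in $[0,1]$ and within $\eps/(10B_1)$ of $f_c(R_1)\in\{0,1\}$, while $|P(R_1)|\le B_1$.
\item If $c-\Delta/2\le R_1\le c$, then $P(R_1)$ and $Q_2(u)$ lie in $[0,\eps/10]$.
\item If $c<R_1<c+\eta$, then $1-Q_1(u)$ and $Q_2(u)$ lie in $[0,\eps/10]$.
\item If $c+\eta\le R_1\le c+\Delta/2$, then $1-Q_1(u)$ and $1-P(R_1)$ lie in $[0,\eps/10]$.
\end{itemize}

It remains to suppress the region $R_1<q+\delta$. Let $Q_3$ be a step polynomial on $[-1,1]$, rising between $q+\delta$ and $q+L^{-2}$, with precision $\eps/(10B_2)$. Its degree is at most $CL^6$. The polynomial $v:=\chi\,Q_3(R_1)\,\tilde v$ has no constant or linear term, and $\|v\|\le e^{CL^6}$. Outside the exceptional set of Lemma \ref{linear} it satisfies $|v-f_c(R_1)|\le\eps$. Since $6e^{-T/2}\le e^{-T/30}$, the step $f_c$ is good.
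\end{proof}

\subsubsection{Proof of Theorem \ref{ultra}}

Let $\eta:=L^{-4}/200$. For $c\ge q_0$ let $P$ be a step polynomial on $[-1,1]$, rising between $c$ and $c+\eta$, with precision $\eps/10$. Then $\chi P(R_1)$ is everywhere within $\eps$ of a step at $c$. So $\bA(q_0,\eta,e^{CL^5},V)$ holds. Property $\bU(q_0,2,V)$ is trivial. Lemma \ref{AtoU} yields $\bU(q_0+2\eta,L^{-2}/2,Ve^{-CL^5})$.

For $\eta=\delta/100$ the number $\delta'$ in Lemma \ref{AtoU} is less than $\delta/2$. Lemmas \ref{UtoA} and \ref{AtoU} therefore show that, for $e^{-L}\le\delta\le L^{-2}/2$,
$$
 \bU(q,\delta,T)\quad\mbox{implies}\quad\bU(q+2L^{-2},\delta/2,Te^{-CL^6}),
$$
provided that the last parameter is at least $\sqrt V$. After at most $2L$ iterations we reach $\delta\le e^{-L}$. The proviso holds throughout, because $L^7=o(\log V)$. Using Lemma \ref{UtoA} once more, we arrive at
\begin{equation}\label{final}
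 \bU(q_0+5/L,e^{-L},Ve^{-CL^7}),\qquad\bA(q_0+6/L,e^{-L}/100,e^{CL^6},Ve^{-CL^7}).
\end{equation}
The first of these properties contains Theorem \ref{ultra}.\hfill$\Box$

\subsection{Moment calculations}\label{moment}

From now on $n=n_N\to\infty$ is the sample size. We first record what Theorems \ref{main} and \ref{gap} have in common.

\begin{lemma}\label{cond}
In the setting of either theorem (with $\gamma'$ small enough) there are numbers $\delta\ge0$ and $\omega,\vartheta,T_0>0$, depending on $N$, such that
$$
 (\vartheta+\delta/\omega+1/T_0)\log n\ \to\ 0
$$
and the following holds for each $q\in\{q_1,\ldots,q_k\}$, with ${\cal I}:=[q-\omega,q+\omega]\subset(q_0,1)$.
\begin{enumerate}
\item[{\rm(a)}] $\zeta({\cal I})\le\vartheta$.
\item[{\rm(b)}] Except with probability $e^{-T_0}$, for all $r\in{\cal I}$, $R_{13}\wedge R_{23}>r$ implies $R_{12}>r-\delta$.
\item[{\rm(c)}] For $r\in{\cal I}$ there are functions $f_r$ with $1_{(r+\delta,1]}\le f_r\le1_{(r,1]}$ to which Corollary \ref{ident} applies with $\eps\le\vartheta$ and $\eps t_*\ge T_0$.
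\end{enumerate}
\end{lemma}
\begin{proof}
For Theorem \ref{main} use (\ref{final}) and take $\delta=e^{-L}$, $\omega=e^{-L/2}$, $\vartheta=e^{-L/4}$ and $T_0=\sqrt V$.

For Theorem \ref{gap} we may assume that $\gamma\le1/2$. Choose a constant $\omega$ such that each interval ${\cal J}:=[q-2\omega,q+2\omega]$ lies in $(q_*,1)$ and has $\zeta({\cal J})\le\exp(-V^\gamma)$. Take $\delta=0$, $\vartheta=\eps=V^{-2\gamma'}$, $T_0=V^{\gamma/2}$ and $f_r=1_{(r,1]}$. Then (a) is clear. Property (b) follows from Theorem \ref{ultra}, since an overlap which exceeds $r$ and avoids ${\cal J}$ exceeds $r+\omega$.

For (c) let $P$ be a step polynomial on $[-1,1]$ rising across ${\cal J}$ with precision $\eps/10$, and define $\chi$ by (\ref{chi}) with the present $\eps$. Then $\chi P(R_1)$ has norm at most $\eps^{-C}$, where $C$ now also depends on $\omega$, and it is within $\eps$ of $f_r(R_1)$ where $R_1\notin{\cal J}$. By Markov's inequality $f_r$ is $(\eps,\eps^{-C},V^\gamma/2)$-good. This gives (c) if $\gamma'$ is small.
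\end{proof}

Fix one of the levels $q$, and put $x:=x_N(q)\ge x_0$ and $y:=1-x$. For $\lambda>0$ define
$$
 W_r(\sigma):=G(\{\tau:\sigma\cdot\tau>r\}),\qquad Z_\lambda(r):=\lambda^{-x}\Big\langle\frac\lambda{1+\lambda W_r}\Big\rangle.
$$
If $G$ were exactly ultrametric, $\lambda^xZ_\lambda(r)$ would be the expected number of clusters, given $G$, in a sample of geometric size with mean $\lambda$. The next lemma shows that $Z_\lambda$ hardly depends on $\lambda$.

\begin{lemma}\label{moments}
There is a function $\theta$, depending only on $x_0$, with $\theta(\lambda)\to0$ as $\lambda\to\infty$, such that, uniformly for $|r-q|\le\omega/2$ and $\lambda,\lambda'\in(0,n^2]$,
$$
 \me Z_\lambda(r)=(1+1/\lambda)^{-y}+o(1),\qquad\me\big((Z_\lambda(r)-Z_{\lambda'}(r))^2\big)\le\theta(\lambda\wedge\lambda')+o(1)
$$
as $N\to\infty$.
\end{lemma}
\begin{proof}
Put $t:=\log(1+\lambda)$ and $t':=\log(1+\lambda')$. Both are $O(\log n)$, so $(t+t')\vartheta\to0$. Also $e^{-T_0}$ is smaller than every negative power of $n$, so the exceptional sets of Corollary \ref{ident} do not affect the estimates below. By (a), $|\zeta(f_c)-y|\le\vartheta$ for all the levels $c$ which occur.

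We have $e^{tf_r}\le1+\lambda1_{(r,1]}\le e^{tf_{r-\delta}}$. Hence (\ref{lin}) and (\ref{trans}) give
$$
 \me\big((1+\lambda W_r(\sigma^1))^{-1}\big)\ =\ (1+\lambda)^{-y}(1+o(1)),
$$
which is the first assertion.

Now let $s=(\sigma^1,\sigma^2)$ and $Y:=1+\lambda W_r(\sigma^1)+\lambda'W_r(\sigma^2)$. For $F_c:=tf_c(R_1)+t'f_c(R_2)$, (\ref{lin}) and (\ref{gg}) give
\begin{equation}\label{two}
 \me_s\big(\av{e^{F_c}}^{-2}\big)\ =\ \exp\big(-(t+t')(y+f_c(R_{12}))+o(1)\big).
\end{equation}
We use this in three ways.
\begin{itemize}
\item Always $Y\le\av{e^{F_{r-\delta}}}$. So $\me_s(Y^{-2})\ge e^{-(t+t')y+o(1)}$ if $R_{12}\le r-\delta$.
\item Let $R_{12}\le r+\delta$. By (b) and Markov's inequality, outside an event of probability $n^5e^{-T_0}$, the set where $R_1$ and $R_2$ both exceed $r+2\delta$ has $G$-measure at most $n^{-5}$. Then $\av{e^{F_{r+2\delta}}}\le(1+o(1))Y$. So these pairs contribute at most $(x+o(1))e^{-(t+t')y}$ to $\me(Y^{-2})$.
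\item Let $R_{12}>r+\delta$ and, say, $\lambda\ge\lambda'$. We have $Y\ge\av{e^{tf_r(R_1)}}$. So (\ref{two}), with $t'$ replaced by $0$, gives $\me_s(Y^{-2})\le e^{-t(1+y)+o(1)}\le e^{-(t+t')y-tx+o(1)}$.
\end{itemize}
By (a) it follows that $M(\lambda,\lambda'):=(1+\lambda)^y(1+\lambda')^y\,\me(Y^{-2})$ satisfies
\begin{equation}\label{M}
 |M(\lambda,\lambda')-x|\ \le\ (1+\lambda\vee\lambda')^{-x_0}+o(1).
\end{equation}
The formula $1/(ab)=\int_0^1(ua+(1-u)b)^{-2}{\rm d}u$ yields
$$
 \me\big(Z_\lambda(r)Z_{\lambda'}(r)\big)\ =\ \int_0^1\frac{M(u\lambda,(1-u)\lambda')}{(u+1/\lambda)^y(1-u+1/\lambda')^y}\,{\rm d}u.
$$
Since $y\le1-x_0$, (\ref{M}) and dominated convergence show that the right side differs from $x\int_0^1(u(1-u))^{-y}{\rm d}u$ by at most $\theta(\lambda\wedge\lambda')/4+o(1)$, for a suitable decreasing function $\theta$ tending to $0$. Expanding the square completes the proof.
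\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{gap}}\label{proof}

We identify the limit for a sample of fixed size $m$, and then show that enlarging the sample from $m$ to $n$ hardly changes the normalized count.

\vspace{2mm}
{\bf Step 1.} (Samples of fixed size) Fix $m$ and put $x_i:=x_N(q_i)$, $1\le i\le k$. By Lemma \ref{cond}(a) and (b), with probability $1-O(\vartheta+e^{-T_0})$, no overlap among the first $m$ replicas is within $\omega$ of a level $q_i$, and the relations $R_{ll'}>q_i$ are equivalence relations. They define $k$ nested partitions.

Let $j<m$, and let $S$ be a block of the $i$th partition of $\{1,\ldots,j\}$, with $l\in S$. Bound $1_{(q_i,1]}$ between $f_{q_i}$ and $f_{q_i-\delta}$. By (\ref{gg}) and (\ref{trans}), outside an event of probability $O(\vartheta+e^{-T_0})$,
\begin{equation}\label{crp}
 \pr(R_{l,j+1}>q_i\,|\,\sigma^1,\ldots,\sigma^j)\ =\ \frac{|S|-x_i}j+O(\vartheta).
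\end{equation}
The extension of the nested partitions to $j+1$ is specified by the finest block which $j+1$ joins, if there is one. Its conditional law is therefore obtained from (\ref{crp}) by taking differences.

The coalescent at the times $-\log x_i$ obeys (\ref{crp}) without error. Indeed, by \cite{bs} and \cite[Theorem 14]{pitman}, its first partition is a Chinese restaurant partition with parameters $(x_1,0)$. Partition $i+1$ arises by merging the blocks of partition $i$ according to an independent restaurant with parameters $(x_{i+1}/x_i,0)$. Suppose that partition $i$ of $\{1,\ldots,j\}$ has $K$ blocks, and that a block $S$ of partition $i+1$ is the union of $b$ of them. By induction on $i$, the element $j+1$ joins $S$ with probability
$$
 \frac{|S|-bx_i}j+\frac{Kx_i}j\cdot\frac{b-x_{i+1}/x_i}K\ =\ \frac{|S|-x_{i+1}}j.
$$
The two families of partitions are thus within total variation distance $O(\vartheta+e^{-T_0})$. In particular, for fixed $m$ and $N\to\infty$,
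\begin{equation}\label{fixed}
 \big(K_m(q_i)/m^{x_i}\big)_{i\le k}\ \to\ \big({\cal N}^{(m)}_{t_i}/m^{e^{-t_i}}\big)_{i\le k}\qquad\mbox{in distribution.}
\end{equation}

\vspace{2mm}
{\bf Step 2.} (Three ways of counting) Fix one level $q$, with $x=x_N(q)$, and let $m\le n$. In the graph defining $K_m(r)$, let $I_m(r)$ be the maximal size of an independent set, and put
$$
 S_m(r)\ :=\ \sum_{l=1}^m\frac1{|\{l'\le m:R_{ll'}>r\}|}.
$$
Each component contributes at least $1$ to this sum. Together with the Caro--Wei bound \cite{alonspencer} this gives $K_m(r)\le S_m(r)\le I_m(r)$.

Let $\delta':=\delta\lceil\log_2n\rceil$, which is at most $\omega/2$ for large $N$. Except with probability $n^3e^{-T_0}$, all triples of the sample satisfy Lemma \ref{cond}(b). Halving of paths then shows, for $r=q$ and $r=q-\delta'$, that two replicas in the same component at level $r+\delta'$ have overlap larger than $r$. Hence $I_m(r)\le K_m(r+\delta')$, and
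\begin{equation}\label{sandwich}
 S_m(q-\delta')\ \le\ K_m(q)\ \le\ S_m(q)\ \le\ I_m(q)\ \le\ S_m(q+\delta').
\end{equation}
Deleting one replica lowers $I_m(q)$ by at most $1$, and does so for at most $I_m(q)$ of the replicas. The Efron--Stein inequality therefore gives
\begin{equation}\label{es}
 {\rm Var}(I_m(q)\,|\,G)\ \le\ \me(I_m(q)\,|\,G).
\end{equation}

\vspace{2mm}
{\bf Step 3.} (Comparison with $Z_\lambda$) Given $G$ and $\sigma^l$, the number of neighbors of $l$ is binomial. Hence
\begin{equation}\label{ES}
 \me(S_m(r)\,|\,G)\ =\ \Big\langle\frac{1-(1-W_r)^m}{W_r}\Big\rangle\ \le\ 2m^xZ_m(r).
\end{equation}
Fix $\epsilon>0$. There are finitely many $c_j\in\rz$ and $a_j>0$ such that
$$
 \Big|\frac{1-e^{-w}}w-\sum_j\frac{c_ja_j}{1+a_jw}\Big|\ \le\ \frac\epsilon{1+w},\qquad w>0.
$$
To see this, multiply by $1+w$ and put $z=w/(1+w)$. The first term becomes a continuous function of $z\in[0,1]$. The closed span of the functions $1/(1+(a-1)z)$, $a>0$, contains all powers of $z$ (differentiate at $a=1$), and so is all of $C[0,1]$.

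For $0<W\le1$ we also have
$$
 0\ \le\ \frac{e^{-mW}-(1-W)^m}W\ \le\ mWe^{-mW}\ \le\ \frac1{1+mW}.
$$
With $\hat Z_m(r):=\sum_jc_ja_j^xZ_{a_jm}(r)$ it follows that
\begin{equation}\label{approx}
 \big|m^{-x}\me(S_m(r)\,|\,G)-\hat Z_m(r)\big|\ \le\ (\epsilon+1/m)Z_m(r).
\end{equation}
By the first part of Lemma \ref{moments}, $\me\hat Z_m(r)$ does not depend on $r\in[q-\delta',q+\delta']$ up to $o(1)$, and $\me Z_m(r)\le1+o(1)$. So the means of the outer terms in (\ref{sandwich}) differ by at most $(2\epsilon+2/m+o(1))m^x$. Now compare $K_m(q)$ successively with $I_m(q)$, with $\me(I_m(q)\,|\,G)$ and with $\me(S_m(q)\,|\,G)$. Using (\ref{sandwich})--(\ref{approx}) we obtain, uniformly for $m\le n$,
\begin{equation}\label{KZ}
 \me\big|m^{-x}K_m(q)-\hat Z_m(q)\big|\ \le\ 5(\epsilon+1/m)+2m^{-x_0/2}+o(1).
\end{equation}

\vspace{2mm}
{\bf Step 4.} (Conclusion) By the second part of Lemma \ref{moments},
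$$
 \lim_{m\to\infty}\limsup_{N\to\infty}\me|\hat Z_n(q)-\hat Z_m(q)|\ =\ 0.
$$
Apply (\ref{KZ}) to $m$ and to $n$. As $\epsilon$ was arbitrary,
$$
 \lim_{m\to\infty}\limsup_{N\to\infty}\me\bigg|\frac{K_n(q_i)}{n^{x_i}}-\frac{K_m(q_i)}{m^{x_i}}\bigg|\ =\ 0,\qquad1\le i\le k.
$$
By M\"ohle's theorem (\ref{moehle}), the right side of (\ref{fixed}) converges in distribution to $(X_{t_1},\ldots,X_{t_k})$ as $m\to\infty$. The standard theorem on iterated weak limits \cite[Theorem 3.2]{billingsley} now gives (\ref{conv}).\hfill$\Box$

\subsection{Appendix}

The following construction is known, see for example \cite{diakonikolas}. We include it together with the norm bound used above.

\begin{lemma}\label{poly}
Let $a<b$, $c\in\rz$, $0<\eta\le b-a$ and $0<\eps'\le1/2$. There is a polynomial $P$ of degree $d\le C_0\eta^{-1}(b-a)\log(1/\eps')$, with $C_0$ universal, such that for $r\in[a,b]$
$$
 0\le P(r)\le1,\qquad P(r)\le\eps'\ \mbox{ if }r\le c,\qquad P(r)\ge1-\eps'\ \mbox{ if }r\ge c+\eta.
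$$
For every polynomial $u$ in $\tau$,
$$
 \|P(u)\|\ \le\ 3(3M)^d,\qquad M:=\max\big(1,\|2u-a-b\|/(b-a)\big).
$$
We call $P$ a step polynomial on $[a,b]$, rising between $c$ and $c+\eta$, with precision $\eps'$.
\end{lemma}
\begin{proof}
Consider the function which is $1/6$ to the left of $c$, is $5/6$ to the right of $c+\eta$, and is linear in between. By Jackson's theorem it is approximated on $[a,b]$ within $1/6$ by a polynomial $P_0$ of degree $O((b-a)/\eta)$. Let $P(r)$ be the probability that a binomial variable with parameters $j:=\lceil18\log(1/\eps')\rceil$ and $P_0(r)$ is at least $j/2$. The pointwise bounds follow from Hoeffding's inequality.

Expand $P$ in the Chebyshev polynomials $T_i$ of the variable $(2r-a-b)/(b-a)$. Since $|P|\le1$ on $[a,b]$, the coefficients are at most $2$ in absolute value. The recursion $T_{i+1}(z)=2zT_i(z)-T_{i-1}(z)$ gives $\|T_i((2u-a-b)/(b-a))\|\le(3M)^i$. Summing over $i\le d$ proves the norm bound.
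\end{proof}

\end{document}
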